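# Arnold's linked-spheres conjecture and fixed points in cotangent disc bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Golé proved that a Hamiltonian diffeomorphism of a small cotangent disc bundle which equals the geodesic flow on the boundary has at least cl(M) fixed points. His boundary condition stands in for a topological one proposed by Arnold in 1965: each boundary sphere should link its image. We prove the cup-length bound under the linking condition alone, for every radius and every metric without conjugate points. In particular, Arnold's conjecture on $T^n\times B^n$, as stated by Golé, is true. We also determine exactly which smooth domains can replace the ball $B^n$.

## 1. Introduction

Let $M$ be a closed connected Riemannian $n$-manifold with universal cover $\tilde M$. Write $\pi$ for the cotangent projection and $\lambda=p\,dq$. Hamiltonians are smooth and depend on $t\in[0,1]$. For a field $\Bbbk$, let $\mathrm{cl}(M;\Bbbk)$ be one plus the largest number of positive-degree cohomology classes with nonzero product. Let $\mathrm{sb}(M;\Bbbk)$ be the sum of the Betti numbers.

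A *chord* of a Hamiltonian $H$ is an orbit $x:[0,1]\to T^*M$ whose projection to $M$ is a contractible loop. It is *closed* if $x(1)=x(0)$; then $x(0)$ is a *contractible fixed point* of the time-one map $F$. The action of an orbit is $\mathcal A_H=\int\lambda-H\,dt$.

Let $W\subset T^*M$ be a compact smooth domain preserved by the flow of $H$, and lift the flow to $T^*\tilde M$. If there is no chord in $\partial W$, the map
$$W_q\to\tilde M,\qquad p\mapsto \pi\tilde F(q,p),$$
has a Brouwer degree at $q$, independent of $q$. We denote it by $\mathrm{lk}(H)$. When the fibre $W_q$ is a ball, this is the linking number of the sphere $\partial W_q$ with its image [G, Appendix B]. We call $H$ *linked* if $\mathrm{lk}(H)$ is defined and nonzero.

**Arnold's conjecture** ([A], in the form stated in [G]). If $H$ is linked on $T^n\times B^n$, then $F$ has at least $n+1$ fixed points.

### Previous results

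- Conley and Zehnder [CZ] obtained $n+1$ fixed points when $H$ is a nondegenerate quadratic polynomial in $p$ near the boundary.
- Golé [G, Theorem 1] treated $W=\{|p|\le C\}$ for any $M$, with $C<\mathrm{inj}(M)$ and the flow on $\partial W$ equal to that of $|p|^2/2$. He obtained $\mathrm{cl}(M)$ contractible fixed points, and $\mathrm{sb}(M)$ if they are nondegenerate.
- Banyaga and Golé [G, Theorem 3] proved the linking conjecture for symplectic twist maps. The general case is stated as open at the end of [G].
- Floer theory handles Hamiltonians that are radial near the boundary, without a small-radius assumption [V, We]. Moreno and van Koert [MvK] find interior periodic points when the boundary flow is a positive reparametrization of the Reeb flow, under index assumptions.
- On $T^n\times B$, the most general results I know are those of Fonda–Ureña [FU1, FU2] and Fonda–Gidoni [FG]. They do not need an invariant boundary, but the displacement must avoid prescribed rays or cones. The introduction of [FU2] asks whether the degree condition alone suffices.

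### New results

Say that a compact smooth domain $B\subset\mathbb R^n$ has a *rational cylinder* if some $k\in\mathbb Z^n\setminus\{0\}$ is tangent to $\partial B$ at every point of a nonempty open subset of $\partial B$. Strictly convex domains and domains with real-analytic boundary have none.

**Theorem 1.** Let $W=T^n\times B$, where $T^n=\mathbb R^n/\mathbb Z^n$.

1. If $B$ has no rational cylinder, then for every linked $H$ preserving $W$, the map $F$ has at least $n+1$ contractible fixed points. In particular, Arnold's conjecture holds.
2. If $B$ has a rational cylinder, there is an autonomous $H$ preserving $W$, with $\mathrm{lk}(H)=\pm1$, such that $F$ has no fixed point.

Part 2 applies to convex domains such as a cube with rounded edges. So a nonzero degree does not suffice in the generality of [FU2].

**Theorem 2.** Let $W=\{|p|\le C\}\subset T^*M$, with any $C>0$. Suppose that $H$ preserves $W$ and that $\mathrm{lk}(H)$ is defined and nonzero in $\Bbbk$. Then $F$ has at least $\mathrm{cl}(M;\Bbbk)$ contractible fixed points in each of the following cases.

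- **(a)** The metric has no conjugate points. Nothing further is assumed about $H$.
- **(b)** Each $H_t$ is constant on $\partial W$, and the lengths of contractible geodesic loops are nowhere dense in $[0,L]$, where $L=\int_0^1\max_{\partial W}|\partial_pH_t|\,dt$.

The length condition in (b) holds for every metric if $L<2\,\mathrm{inj}(M)$, and for every $L$ on compact rank-one symmetric spaces.

**Addendum.** Suppose each $H_t$ is constant on $\partial W$ with positive outward derivative, and $L<2\,\mathrm{inj}(M)$. Then $\mathrm{lk}(H)=1$ automatically. If the contractible fixed points are nondegenerate, there are at least $\mathrm{sb}(M;\Bbbk)$ of them.

Golé's theorem is the case $|\partial_pH|\equiv C<\mathrm{inj}(M)$ on $\partial W$. The Addendum is included so that his theorem is recovered in full; I claim no novelty for it. Under linking alone, I obtain the nondegenerate count $2^n$ only for $n\le2$ (see §5).

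The existence statements follow from one criterion. Let $\rho:T^*M\to\mathbb R$ be smooth, proper and bounded below, with $0$ a regular value, and let $W=\{\rho\le0\}$. Suppose that on $W$
$$H_t=h_t+\rho\,a_t,\qquad \{h_t,\rho\}\equiv0, \tag{1}$$
where $h,a$ are smooth and compactly supported on $T^*M$, and the bracket vanishes on all of $T^*M$. Put $L=\int_0^1\max_{\partial W}|a_t|\,dt$. Let $\mathcal S$ be the compact set consisting of

- the actions of the chords of $h$ in $\{\rho\ge0\}$, and
- the actions of the chords of $h+\sigma\rho$ in $\partial W$, for $|\sigma|\le L$.

**Theorem 3.** If $\mathcal S$ is nowhere dense and $\mathrm{lk}(H)$ is defined and nonzero in $\Bbbk$, then $F$ has at least $\mathrm{cl}(M;\Bbbk)$ contractible fixed points in $W$.

**Method.** The usual approach extends $H$ beyond $W$ without creating periodic orbits, and linking alone does not allow this. We let the extension create orbits. The exterior orbits contribute local systems of finite rank on $M$ to the action filtration. Each isolated interior orbit contributes a local system on which positive-degree cohomology acts by zero. A trace argument separates the two kinds of contribution, however their actions interleave.

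## 2. A trace lemma

Let $\mathcal L=\mathrm{Fun}(M,D(\Bbbk))$ be the stable symmetric monoidal $\infty$-category of derived local systems on $M$, with stalkwise tensor product and unit $\mathbf 1$. For $M=T^n$ it is the derived category of $\Bbbk[\mathbb Z^n]$-modules.

A class $\alpha\in H^k(M;\Bbbk)$ is a map $\mathbf 1\to A$, where $A=\mathbf 1[k]$. It gives natural maps $\alpha_X:X\to A\otimes X$. We call maps $X\to A\otimes X'$ *twisted*. They are composed by tensoring the twists, which are reordered using the symmetry of $\otimes$.

Call $X$ *null* if $\alpha_X\simeq0$ for every $\alpha$ of positive degree. Call $X$ *finite* if its stalks have finite-dimensional total homology, and then write $\chi(X)$ for the Euler characteristic of a stalk.

The finite objects are the dualizable ones. So a twisted endomorphism $u:Y\to A\otimes Y$ of a finite object has a trace $\operatorname{tr}u:\mathbf 1\to A$. We use three standard properties.

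- **(T1)** $\operatorname{tr}(\mathrm{id}_Y)=\chi(Y)$, and $\operatorname{tr}(\alpha u)=\alpha\operatorname{tr}u$ [PS].
- **(T2)** $\operatorname{tr}(uv)=\operatorname{tr}(vu)$ for twisted maps in opposite directions between finite objects, with the twists identified by the symmetry [PS].
- **(T3)** Given a twisted endomorphism $(u,u')$ of an arrow $Y\to Y'$ of finite objects, let $u''$ be the induced map on the cofibre. Then $\operatorname{tr}u'=\operatorname{tr}u+\operatorname{tr}u''$ [Ma, GPS, R].

The twisted case of (T3) follows from the untwisted one by extending scalars to the square-zero algebra $\Bbbk\oplus\Bbbk[k]$.

The next statement is a version with traces of the classical ghost lemma.

**Lemma 4.** Let $0=X_0\to X_1\to\dots\to X_m$ be maps in $\mathcal L$, with $X_m$ finite. Suppose that $N$ of the successive cofibres are null, and that the others are finite with Euler characteristics summing to $e$. Then for all classes $\alpha_1,\dots,\alpha_N$ of positive degree,
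$$(\chi(X_m)-e)\,\alpha_1\cdots\alpha_N=0.$$

*Proof.* Say that $(X,\alpha,e)$ is *good* if there are a finite $Y$, an untwisted map $a:X\to Y$ and a map $b:Y\to A\otimes X$ with
$$ba\simeq\alpha_X,\qquad \operatorname{tr}(ab)=e\alpha .$$
The triple $(0,1,0)$ is good. Let $(X,\alpha,e)$ be good and let $\iota:X\to X'$ have cofibre $V$.

*If $V$ is finite, then $(X',\alpha,e+\chi(V))$ is good.* Let $Y'$ be the pushout of $Y\leftarrow X\to X'$, with its map $a':X'\to Y'$. The cofibre of $Y\to Y'$ is $V$, so $Y'$ is finite. By the homotopy $ba\simeq\alpha_X$ and the universal property of the pushout, the morphism of arrows defined by $\alpha$ factors as
$$(X\to X')\xrightarrow{(a,a')}(Y\to Y')\xrightarrow{(b,b')}A\otimes(X\to X').$$
On cofibres the first morphism is the identity of $V$, so the second is $\alpha_V$. By (T3) and (T1), $\operatorname{tr}(a'b')=e\alpha+\chi(V)\alpha$.

*If $V$ is null and $\gamma:\mathbf 1\to A'$ has positive degree, then $(X',\gamma\alpha,e)$ is good.* There is a fibre sequence of mapping spaces
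$$\mathrm{Map}(X',A'\otimes X)\to\mathrm{Map}(\iota,A'\otimes\iota)\to\mathrm{Map}(V,A'\otimes V).$$
Since $\gamma_V\simeq0$, there is $\beta:X'\to A'\otimes X$ with both $\beta\iota\simeq\gamma_X$ and $\iota\beta\simeq\gamma_{X'}$.

Put $Y'=A'\otimes Y$, and let $z:Y'\to A'\otimes Y$ be the identity, regarded as a twisted map to $Y$. Define the untwisted map $a':X'\to Y'$ by $za'=a\beta$, and put $b'=\iota bz$. Then $b'a'=\iota ba\beta\simeq(\gamma\alpha)_{X'}$. By (T2),
$$\operatorname{tr}(a'b')=\operatorname{tr}(za'\iota b)=\operatorname{tr}(a\beta\iota b)=\gamma\operatorname{tr}(ab)=e\gamma\alpha .$$

By induction $(X_m,\alpha,e)$ is good for $\alpha=\alpha_N\cdots\alpha_1$. Since $X_m$ is finite,
$$\chi(X_m)\alpha=\operatorname{tr}(ba)=\operatorname{tr}(ab)=e\alpha.\qquad∎$$

## 3. A critical point theorem

For a space $X$ over $M$, let $\mathcal C(X)\in\mathcal L$ be the local system of chains on the homotopy fibres of $X\to M$. For $X'\subset X$, let $\mathcal C(X,X')$ be the cofibre of $\mathcal C(X')\to\mathcal C(X)$. The functor $\mathcal C$ preserves weak equivalences and homotopy colimits, so it satisfies excision. We need two more facts.

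**(C1)** *If $X$ maps into a contractible subset of $M$, then $\mathcal C(X,X')$ is null.*

Indeed, it has the form $i_!V$, where $i$ is the inclusion of a point. By the projection formula, $\alpha$ acts through $i^*\alpha=0$.

**(C2)** *Suppose $H_*(X_q,X'_q)\to H_*(X|_D,X'|_D)$ is an isomorphism for every sufficiently small contractible open $D\subset M$ and every $q\in D$. Then the stalks of $\mathcal C(X,X')$ have homology $H_*(X_q,X'_q)$.*

This is the homology fibration criterion of [MS]. To see it, take a fine finite good cover. The complexes $C_*(X|_D,X'|_D)$ on its nonempty intersections $D$ glue to a local system $V$, because the transition maps are equivalences. Then $\mathcal C(X,X')=\operatorname{colim}_D j_{D!}j_D^*V=V$, where $j_D:D\to M$ is the inclusion.

Now let $E\to M$ be a smooth bundle with closed fibres and let $f:E\to\mathbb R$ be smooth. Write $d^v$ for the differential along the fibres, and put $\Sigma=\{d^vf=0\}$. For an open and closed subset $\Sigma'\subset\Sigma$, let $\deg\Sigma'$ be the Poincaré–Hopf index of $\nabla(f|_{E_q})$ around $\Sigma'\cap E_q$. It does not depend on $q$.

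**Proposition 5.** Let $\Sigma=\Sigma_0\sqcup\Sigma_1$, and let $w:E\to[0,1]$ be smooth and equal to $i$ near $\Sigma_i$. Suppose that for some $\delta>0$:

1. $d^vf+c\,d^vw\ne0$ outside $\Sigma$ whenever $|c|\le6\delta$;
2. $f(\Sigma_1)$ contains no closed interval of length $\delta$.

If $\deg\Sigma_0\neq0$ in $\Bbbk$, then $f$ has at least $\mathrm{cl}(M;\Bbbk)$ critical points in $\Sigma_0$.

*Proof.* We may assume that $\Sigma_0$ contains finitely many critical points. Let $N$ be the number of their distinct values. By hypothesis 2, we can choose levels $a_0<\dots<a_m$, with $a_0<\min f$, $a_m>\max f$ and gaps at most $2\delta$, which avoid these values and $f(\Sigma_1)$. Fix consecutive levels $a$ and $a+\ell$.

Choose a smooth $\kappa:[0,1]\to[0,1]$ with $\kappa=0$ on $[0,0.6]$, $\kappa(1)=1$ and $0\le\kappa'\le3$. Put $w_0=\kappa(1-w)$ and $w_1=\kappa(w)$. For $s,t\in[0,2\delta]$ set
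$$f_{s,t}=f-sw_0-tw_1,\qquad X(s,t)=\{f_{s,t}\le a\}.$$
By hypothesis 1, the fibrewise critical set of $f_{s,t}$ is $\Sigma$. This function equals $f-s$ near $\Sigma_0$ and $f-t$ near $\Sigma_1$. We study the two inclusions
$$\{f\le a\}=X(0,0)\subset X(0,\ell)\subset\{f\le a+\ell\}.$$

*The first inclusion has finite cofibre.* On $\{w<0.6\}$ the sets $X(s,\ell)$ and $X(s,0)$ coincide. On $\{w>1/2\}$ they do not depend on $s$. By excision, the inclusion
$$(X(0,\ell),X(0,0))\subset(X(s,\ell),X(s,0))$$
is a homology isomorphism over every subset of $M$.

Given $q$, use Sard's theorem to choose $s$ with $a+s$ a regular value of $f|_{E_q}$. Then $a$ is a regular value of both $f_{s,0}$ and $f_{s,\ell}$ on all fibres near $q$. By Ehresmann's theorem, $X(s,0)$ and $X(s,\ell)$ are bundles of compact manifolds near $q$.

Thus (C2) applies, and $\mathcal C(X(0,\ell),X(0,0))$ is finite. By Poincaré–Hopf, its Euler characteristic is
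$$\chi(X(s,\ell)_q)-\chi(X(s,0)_q)=\deg\bigl(\Sigma_1\cap\{a<f<a+\ell\}\bigr).$$

*The second inclusion is a composite of maps with null cofibres, one for each critical value on $\Sigma_0$ in $(a,a+\ell)$.* Put
$$\psi_s=f-s-(\ell-s)w_1,\qquad Z_s=\{\psi_s\le a\},\qquad 0\le s\le\ell.$$
These sets increase from $X(0,\ell)$ to $\{f\le a+\ell\}$. By hypothesis 1, $\psi_s$ has the same critical points as $f$. On $\Sigma_1$ we have $\psi_s=f-\ell\ne a$. So $a$ is a regular value of $\psi_s$ unless $a+s$ is one of the $N$ critical values. Along a monotone smooth family of regular sublevel sets, the inclusions are homotopy equivalences.

Let $s$ be an exceptional parameter and let $\epsilon$ be small. Linear interpolation of the defining functions shows in the same way that
$$\{\psi_s\le a-\epsilon\}\subset Z_{s-\epsilon}\quad\text{and}\quad Z_{s+\epsilon}\subset\{\psi_s\le a+\epsilon\}$$
are homotopy equivalences. Let $\Gamma$ be the finite set of critical points of $\psi_s$ at level $a$. By the second deformation lemma [Ch, Chapter I, §§3–4], the inclusions $Z_s\subset\{\psi_s\le a+\epsilon\}$ and $\{\psi_s\le a-\epsilon\}\subset Z_s\setminus\Gamma$ are also homotopy equivalences. Hence
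$$\mathcal C(Z_{s+\epsilon},Z_{s-\epsilon})\simeq\mathcal C(Z_s,Z_s\setminus\Gamma).$$
This is null, by excision to small neighbourhoods of the points of $\Gamma$ and (C1).

Altogether, $\mathcal C(E)$ has a filtration with $N$ null cofibres, the remaining cofibres being finite with total Euler characteristic $\deg\Sigma_1$. The object $\mathcal C(E)$ is itself finite, with Euler characteristic $\chi(E_q)=\deg\Sigma_0+\deg\Sigma_1$. By Lemma 4, every product of $N$ positive-degree classes vanishes. Hence $N\ge\mathrm{cl}(M;\Bbbk)$. ∎

## 4. Generating functions

A function $S(y,\xi)$ on $P'\times\mathbb R^k$ *generates* a Legendrian $\Lambda\subset J^1P'$ if $0$ is a regular value of $\partial_\xi S$, and $(y,\xi)\mapsto(y,\partial_yS,S)$ is a diffeomorphism from $\{\partial_\xi S=0\}$ onto $\Lambda$.

We use the theorem of Chekanov and Chaperon [Che, Cha]: *if $P'$ is closed and $\Lambda$ is Legendrian isotopic to the 1-jet of a function, then $\Lambda$ has a generating function equal to a nondegenerate quadratic form in $\xi$ outside a compact set.*

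Put $r_0=\mathrm{inj}(M)/4$ and $\mathcal P=(\tilde M\times\tilde M)/\pi_1M$. The distance in $\tilde M$ defines a proper function $\mathrm{dist}$ on $\mathcal P$. If the lifted time-one map of a Hamiltonian $K$ sends $(q,p)$ to $(Q,P)$, put
$$\iota_K(q,p)=\bigl((q,Q),(-p,P),\mathcal A_K\bigr)\in J^1\mathcal P.$$
This is a Legendrian embedding of $T^*M$, because $d\mathcal A_K=P\,dQ-p\,dq$.

**Lemma 6.** Let $R>0$ and $\mu=r_0/(2R)$. Suppose $K'=\mu|p|^2/2$ for $|p|\ge R$. Then there are a closed manifold $P'$, containing a large compact domain of $\mathcal P$, and a Legendrian $\Lambda\subset J^1P'$ with a generating function $S$ as above, such that $\iota_{K'}(\{|p|<2R\})$ is open in $\Lambda$ and contains all points of $\Lambda$ over $\{\mathrm{dist}<r_0\}$.

*Proof.* Put $K^s=(1-s)\mu|p|^2/2+sK'$ for $s\in[0,1]$. Let $A_*$ bound the actions of all these Hamiltonians on $\{|p|\le2R\}$. Choose a smooth function $\varsigma$ such that

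- $\varsigma(r)=r^2/(2\mu)$ on $[0,r_0]$;
- $\varsigma'>2R$ on $(r_0,2r_0]$;
- $\varsigma>A_*$ on $[2r_0,\infty)$;
- $\varsigma$ is constant on $[3r_0,\infty)$.

Then $S_0=\varsigma\circ\mathrm{dist}$ is smooth. The part of $j^1S_0$ over $\{\mathrm{dist}\le r_0\}$ is $\iota_{K^0}(\{|p|\le2R\})$. Replace this part by $\iota_{K^s}(\{|p|\le2R\})$, which changes nothing where $|p|\ge R$.

The new part is disjoint from the rest of $j^1S_0$, where either $|p|>2R$ or the function value exceeds $A_*$. So we obtain a compactly supported Legendrian isotopy. Take a smooth compact domain of $\mathcal P$ whose interior contains $\{\mathrm{dist}\le3r_0\}$ and the projections of the moving parts. Double it if it has boundary, extend $S_0$ by its constant value, and apply the cited theorem. ∎

The point of the next proposition is that $\delta$ does not depend on the extension.

**Proposition 7.** Suppose $H$ preserves $W$ and $\mathrm{lk}(H)$ is defined and nonzero in $\Bbbk$. There is $\delta>0$ with the following property. Suppose $H$ has a compactly supported extension $K$ to $T^*M$ such that the set of actions of its chords outside $W$ contains no closed interval of length $\delta$. Then $F$ has at least $\mathrm{cl}(M;\Bbbk)$ contractible fixed points in $W$.

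*Proof.* **Choice of $\delta$.** For $y\in W$, take the orbit ending at $y$, project it to $M$ and lift it to $\tilde M$. Let $\Delta(y)$ be the distance between the two endpoints. The zero set of $\Delta$ is compact and lies in $\operatorname{int}W$. Choose a smooth $\zeta:T^*M\to[0,1]$, supported in $\operatorname{int}W$ and equal to $1$ near that set.

By compactness there is $v_0\in(0,r_0)$ such that, for $(q,\eta)\in\operatorname{supp}d\zeta$ and $v\in T_qM$ with $|v|\le v_0$,
$$y=\eta\circ(d_v\exp_q)^{-1}\ \text{ lies in } W\quad\text{and}\quad\Delta(y)>v_0. \tag{2}$$
Choose $\delta$ with $6\delta\max|\partial_p\zeta|<v_0$.

**The function.** Let $K$ be given. Choose $R$ so that $W$ and $\operatorname{supp}K$ lie in $\{|p|<R-1\}$. Choose a smooth function $\tau$, constant on $[0,R-1]$, with $0<\tau'(r)\le r$ for $r>R-1$ and $\tau(r)=r^2/2$ for $r\ge R$. Put $K'=K+\mu\tau(|p|)$, with $\mu=r_0/(2R)$.

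For $R-1<|p|\le2R$, the orbits of $K'$ project to geodesics of length in $(0,r_0]$, so they are not chords. The remaining chords of $K'$ in $\{|p|\le 2R\}$ are chords of $K$, with actions shifted by one constant.

Take $S$ from Lemma 6, with its quadratic form normalized as $G_0(\xi)=\frac12(|\xi_+|^2-|\xi_-|^2)$. Choose a smooth fibre-preserving map $\vartheta:TM\to TM$ with $|\vartheta|<r_0$, equal to $v$ for $|v|\le v_0$ and to $0$ for large $|v|$. For $e=(q;v,\eta,\xi)$ in $TM\oplus T^*M\oplus\mathbb R^k$, put
$$G(e)=G_0(\xi)-\langle\eta,v\rangle,\qquad u(e)=S(q,\exp_q\vartheta(v),\xi)-G_0(\xi).$$
The fibrewise gradient of $G$ has norm $|e|$. The function $u$ and its fibrewise gradient are bounded.

Let $\beta$ be a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $T$ put
$$f=\beta\!\left(\tfrac{|e|}{4T}\right)G+\beta\!\left(\tfrac{|e|}{T}\right)u,\qquad w=1-\beta\!\left(\tfrac{|e|}{T}\right)\zeta(q,\eta).$$
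Both functions extend smoothly to the sphere bundle $E$ obtained by fibrewise one-point compactification. We check the hypotheses of Proposition 5 in three regions, with $|c|\le6\delta$.

**The region $T\le|e|\le4T$.** The fibrewise gradient of $f+cw-G$ is bounded independently of $T$. So $d^v(f+cw)\ne0$ here when $T$ is large.

**The region $|e|\ge4T$.** Here $w=1$. In orthonormal frames, $f$ is the same function on every fibre. By Sard's theorem its fibrewise critical values form a compact set of measure zero.

**The region $|e|\le T$.** Here $f=S(q,\exp_q\vartheta(v),\xi)-\langle\eta,v\rangle$. Its fibrewise critical points are given by
$$v=0,\qquad\partial_\xi S=0,\qquad\eta=\partial_QS.$$
For large $T$ they correspond bijectively to the chords of $K'$ in $\{|p|<2R\}$. The endpoint of the chord is $(q,\eta)$, and the value of $f$ is its action. The remaining derivative of $f$ is $\partial_qS+\partial_QS=P-p$. So critical points of $f$ correspond to closed chords.

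Let $\Sigma_0$ correspond to the chords in $W$, and put $\Sigma_1=\Sigma\setminus\Sigma_0$. Then $w=i$ near $\Sigma_i$. The set $f(\Sigma_1)$ is the union of a null set and a compact set containing no closed interval of length $\delta$. So hypothesis 2 holds.

For hypothesis 1, it remains to exclude a zero of $d^v(f+cw)$ with $|e|\le T$ and $(q,\eta)\in\operatorname{supp}d\zeta$. At such a zero, the $\eta$-derivative gives $v=-c\,\partial_p\zeta$, so $|v|<v_0$. The other derivatives give $\partial_\xi S=0$ and $\partial_QS=y$, with $y$ as in (2). By Lemma 6, the orbit of $K'$ ending at $y$ has lifted base endpoints $q$ and $\exp_qv$. Since $y\in W$, it is an orbit of $H$. Hence $\Delta(y)=|v|<v_0$, contradicting (2).

**The degree.** Fix $q$. Near $\Sigma_0$ the fibrewise gradient of $f$ is $(\partial_vS-\eta,-v,\partial_\xi S)$. Eliminating $\eta$, we see that $\pm\deg\Sigma_0$ is the local degree of
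$$(Q,\xi)\mapsto(Q,\partial_\xi S(q,Q,\xi))$$
at $(q,0)$, along the chords in $W$.

Let $Z$ be the open part of $\{\partial_\xi S(q,\cdot,\cdot)=0\}$ corresponding to the ball $\{p\in T_q^*M:|p|<2R\}$. It is a regular zero set in an open subset of $\tilde M\times\mathbb R^k$, because the initial point $q$ defines a submersion on $\iota_{K'}(\{|p|<2R\})$. This orients $Z$, and the local degree above is, up to sign, that of $Q|_Z$. Since $Z$ is connected, its orientation agrees with that of the ball up to one global sign. Therefore $\deg\Sigma_0=\pm\mathrm{lk}(H)$.

Proposition 5 now completes the proof. ∎

## 5. The existence theorems

### Proof of Theorem 3

Choose smooth functions $b_\epsilon$ with $b_\epsilon(r)=r$ for $r\le0$, with $0\le b_\epsilon'\le1$, and with $b'_\epsilon=0$ on $[\epsilon,\infty)$. Then
$$K^\epsilon=h+b_\epsilon(\rho)\,a$$
is a compactly supported extension of $H$. On $\{\rho\ge0\}$ we have, uniformly,
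$$K^\epsilon=h+O(\epsilon),\qquad X_{K^\epsilon}=X_h+b_\epsilon'(\rho)\,a\,X_\rho+O(\epsilon).$$

We claim that the actions of the exterior chords lie in any given neighbourhood of $\mathcal S$ once $\epsilon$ is small.

Let $x_j$ be exterior chords for $\epsilon_j\to0$. Chords outside a fixed compact set are constant and have action $0\in\mathcal S$. Otherwise, after passing to a subsequence, $x_j$ converges uniformly to a path $x$, and $b'_{\epsilon_j}(\rho(x_j))\,a_t(x_j)$ converges weak-$*$ in $L^\infty$ to a function $c(t)$. Then
$$\dot x=X_{h_t}(x)+c(t)X_\rho(x),$$
the projection of $x$ is a contractible loop, and the actions converge to $\int_x\lambda-h\,dt$.

The function $\rho$ is constant along $x$. If $\rho(x)>0$, then $c=0$ and $x$ is a chord of $h$.

If $\rho(x)=0$, then $|c(t)|\le\max_{\partial W}|a_t|$. The flows of $h$ and $\rho$ commute, so
$$x(t)=\varphi_\rho^{\sigma(t)}\varphi_h^t(x(0)),\qquad\sigma(t)=\int_0^tc,\qquad|\sigma(1)|\le L.$$
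Since $\{h_t,\rho\}=0$, the pullback of $\lambda-h\,dt$ under $(s,t)\mapsto\varphi^s_\rho\varphi^t_h(x(0))$ is closed. Replacing $\sigma(t)$ by $t\sigma(1)$ therefore preserves the endpoints, the homotopy class and the integral. The resulting path is a chord of $h+\sigma(1)\rho$ in $\partial W$.

In both cases the limit action lies in $\mathcal S$, which proves the claim.

Take $\delta$ from Proposition 7. The compact nowhere dense set $\mathcal S$ has a neighbourhood containing no interval of length $\delta$. Apply Proposition 7 to $K^\epsilon$ for small $\epsilon$. ∎

**Lemma 8.** If all the chords in the definition of $\mathcal S$ are closed, then $\mathcal S$ is nowhere dense.

*Proof.* Regard the action and the endpoint $(Q,P)$ as functions of the initial point $(q,p)\in T^*M$, or of $((q,p),\sigma)\in\partial W\times\mathbb R$. In both cases $d\mathcal A=P\,dQ-p\,dq$; in the second, the term $-\rho\,d\sigma$ vanishes.

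The function $\mathcal A-\langle p,\exp_q^{-1}Q\rangle$ is smooth near the closed chords. At each of them it equals $\mathcal A$ and has zero differential. By Sard's theorem, the compact set $\mathcal S$ has measure zero. ∎

### Proof of Theorem 1, part 1

Choose a defining function $\rho=\rho(p)$. Invariance of $\partial W$ gives $\langle\partial_qH_t,\nabla\rho\rangle=0$ on $\partial W$.

For each $k\in\mathbb Z^n\setminus\{0\}$, the closed set $\{p\in\partial B:\langle k,\nabla\rho(p)\rangle=0\}$ is nowhere dense. By Baire's theorem, the linear flow in the direction $\nabla\rho(p)$ is minimal on $T^n$ for a dense set of $p\in\partial B$. Hence $H_t|_{\partial W}$ does not depend on $q$.

So (1) holds with $h=h_t(p)$. The flow of $h+\sigma\rho$ preserves $p$, so all its chords are closed. Apply Lemma 8 and Theorem 3, using $\mathrm{cl}(T^n;\mathbb Q)=n+1$. ∎

**Remark.** Contractible fixed points are the zeros of $(Q-q,P-p):W\to\mathbb R^{2n}$. This map has degree $0$, since $P=p$ on $\partial W$. If they are all nondegenerate, their number is therefore even. For $n=2$ there are then at least four.

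### Proof of Theorem 2

Put $\rho=(|p|^2-C^2)/(2C)$. On $\partial W$ it generates the unit-speed geodesic flow.

**Case (b).** After subtracting a function of $t$, we can take $h=0$ in (1). Then $|a_t|=|\partial_pH_t|$ on $\partial W$. The set $\mathcal S$ consists of $0$ and the numbers $\pm C\ell$, where $\ell\le L$ is the length of a contractible geodesic loop. Theorem 3 applies.

**Case (a).** Invariance of $\partial W$ says that $H_t|_{\partial W}$ is a first integral of the geodesic flow. So (1) holds with
$$h_t=\beta(|p|)\,H_t(q,Cp/|p|),$$
where $\beta$ is a cutoff supported near $C$ with $\beta(C)=1$. On each level $|p|=r>0$, the vector field of $h_t+\sigma\rho$ is invariant under the geodesic flow. Identify this level with the unit tangent bundle $SM$. By the next lemma all chords on it are closed, so Lemma 8 and Theorem 3 finish the proof. ∎

**Lemma 9.** Suppose $M$ has no conjugate points. Let $X_t$, $t\in[0,1]$, be a smooth family of vector fields on $SM$, each invariant under the geodesic flow. If a lifted trajectory $(q(t),v(t))$ in $S\tilde M$ has $q(1)=q(0)$, then $v(1)=v(0)$.

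*Proof.* Write the equations of $X_t$ as $\dot q=V_t(v)$ and $Dv/dt=V_t'(v)$. By invariance, $V_t(v)$ and $V_t'(v)$ are the initial value and derivative of a bounded Jacobi field along the geodesic $\gamma_v$.

Let $U_R(v)$ be the Hessian at $\gamma_v(0)$ of the distance in $\tilde M$ from $\gamma_v(-R)$. It is continuous in $v$. By the triangle inequality, it decreases with $R$ and is bounded below by $-U_1(-v)$. So the $U_R$, $R\ge1$, are uniformly bounded and converge pointwise to a limit $U_\infty$.

On a closed manifold without conjugate points, bounded perpendicular Jacobi fields belong to the Green bundles [E, Proposition 2.12]; that is, they satisfy $J'(0)=U_\infty J(0)$. The tangential part of a bounded Jacobi field is parallel, and $U_\infty(v)v=0$. Hence $V'_t=U_\infty V_t$.

The continuous functions
$$g_R=\langle U_RV_t-V_t',V_t\rangle=\langle(U_R-U_\infty)V_t,V_t\rangle$$
decrease to $0$ on $[0,1]\times SM$. By Dini's theorem they converge uniformly. Since $0\le U_R-U_\infty\le c$ for a constant $c$, we have $|U_RV_t-V'_t|^2\le c\,g_R$. So $U_RV_t\to V_t'$ uniformly.

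Put $o=\gamma_{v(0)}(-R)$, $\nu=\nabla\mathrm{dist}(o,\cdot)$ and $z(t)=v(t)-\nu(q(t))$. Then $z(0)=0$. With $R(t)=\mathrm{dist}(o,q(t))\ge R-\max|V|$, we have
$$\frac{Dz}{dt}=V'_t(v)-U_{R(t)}(\nu)V_t(v)=V'_t(\nu)-U_{R(t)}(\nu)V_t(\nu)+O(|z|),$$
where the implied constant is independent of large $R$. By Gronwall's inequality, $z(1)\to0$ as $R\to\infty$. But $q(1)=q(0)$ gives $z(1)=v(1)-v(0)$ for every $R$. ∎

### Proof of the Addendum

Write $H=\rho a$, with $a>0$ on $\partial W$. For $t\in(0,1]$, boundary orbits over $[0,t]$ project to geodesics of length in $(0,2\,\mathrm{inj}(M))$. These are never loops. So the degree defining $\mathrm{lk}$ is the same for all the time-$t$ maps. For small $t$ it is the degree of $\partial_pH_0$, which points outward on the boundary. Hence $\mathrm{lk}(H)=1$.

Let $\zeta_0$ be a compactly supported cutoff equal to $1$ near $W$. Take $R$ so large that $a$ and $\zeta_0$ are supported in $\{|p|<R\}$ and $L+\mu C<2\,\mathrm{inj}(M)$, where $\mu=r_0/(2R)$. Put
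$$K'=b_\epsilon(\rho)(a-\mu C\zeta_0)+\mu|p|^2/2 .$$
On $W$ this equals $H$ plus a constant.

As in the proof of Theorem 3, limits as $\epsilon\to0$ of exterior orbits in $\{|p|\le2R\}$ project to geodesics. Their lengths are positive and at most $\max(L+\mu C,r_0)$, so they are not loops. For small $\epsilon$ there are therefore no exterior chords in this region.

Take $S$ from Lemma 6. The critical points of $(q,\xi)\mapsto S(q,q,\xi)$ on $M\times\mathbb R^k$ are exactly the contractible fixed points of $F$. Both notions of nondegeneracy mean that the graph of $F$ is transverse to the conormal bundle of the diagonal. The Morse inequalities for a function quadratic at infinity give the bound $\mathrm{sb}(M;\Bbbk)$. ∎

## 6. The counterexample: Theorem 1, part 2

The construction uses a folded curve, in the spirit of the planar counterexample of Martins and Ureña [MU].

**A function near a folded circle.** In $(\mathbb R/2\pi\mathbb Z)\times\mathbb R$ consider
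$$Z=\{(\theta,z):z^3-z=\cos\theta\}.$$
This is a smooth circle in $\{|z|<2\}$ that winds once around the cylinder. When oriented to wind positively, it passes through $(\pi/2,0)$ with $\theta$ decreasing.

Take a small rectangle around that point which $Z$ crosses from side to side as a graph over an interval $I$ of values of $\theta$. Let $m\ge0$ be a smooth function supported in the interior of $I$, with $\int m=6\pi$. On a thin annular neighbourhood of $Z$, consider the closed 1-form equal to $(3+m(\theta))\,d\theta$ inside the rectangle and to $3\,d\theta$ outside it. Its period is $6\pi-6\pi=0$, so it equals $du$ for some function $u$.

For $y\in\mathbb R^{n-2}$ put
$$g=\tfrac14z^4-\tfrac12z^2-z\cos\theta+u+|y|^2 .$$
On a small neighbourhood $U$ of $Z\times\{0\}$ we have
$$\partial_\theta g>0,\qquad\{d_{z,y}g=0\}\cap U=Z\times\{0\}. \tag{3}$$
Shrink $U$ and extend $g$ to a compactly supported function of $(\theta,z,y)$. Choose a cutoff $\zeta(\theta,z,y)\in[0,1]$, supported in $U$ and equal to $1$ near $Z\times\{0\}$. By rescaling $(z,y)$, we can make both supports as thin as we wish.

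**The Hamiltonian.** After a change of coordinates in $GL_n(\mathbb Z)$, the rational cylinder is tangent to the $p_n$-axis. Near one of its points $p_*$, choose coordinates $(r,y,z)$ centred at $p_*$ such that

- $z=p_n-p_{*,n}$;
- $r$ and $y$ depend only on $p_1,\dots,p_{n-1}$;
- $B=\{r\le0\}$ locally.

Put $\theta=2\pi q_n$. Let $H^0(p)$ be a function on $\mathbb R^n$ with no critical points, equal to $r$ on a small coordinate box around $p_*$. It is obtained by interpolating between $r$ and its linearization in a small ball. Set
$$H=H^0(p)+\epsilon\,\beta(r)\,g(\theta,z,y)-2\,b(r)\,\zeta(\theta,z,y),$$
with the last two terms supported in the box. The choices are made in this order:

1. $\beta$ is a cutoff equal to $1$ near $0$.
2. $\epsilon>0$ satisfies $\epsilon|\beta'g|<1$.
3. $b$ is supported where $\beta=1$, with $b(0)=0$ and $b'(0)=1$. Its supremum norm is so small that $2|b\,\partial_\theta\zeta|<\epsilon\,\partial_\theta g$ on $\operatorname{supp}\zeta$.

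**Invariance.** The flow preserves $p_1,\dots,p_{n-1}$, hence preserves $r$ in the box. Outside the box it preserves $p$. So it preserves $T^n\times B$.

**No critical points.** On $\operatorname{supp}b\times\operatorname{supp}\zeta$ we have $\partial_\theta H>0$. Elsewhere in the box, $\partial_rH=1+\epsilon\beta'g>0$. Outside the box, $H=H^0$.

**Linking.** For $s\in[0,1]$, let $H^{(s)}$ be obtained by replacing $b$ with $sb$. On $T^n\times\partial B$, inside the box,
$$d_pH^{(s)}=(1-2s\zeta)\,dr+\epsilon\,d_{z,y}g.$$
By (3), this vanishes only when $s=\frac12$ and $(\theta,z,y)\in Z\times\{0\}$. In particular, $\partial_pH\ne0$ on $T^n\times\partial B$.

For $s=0$ the fibre derivative has no zero in $B$, so it has degree $0$. For $\theta=0$ the homotopy has exactly one zero in $[0,1]\times\partial B$, and this zero is nondegenerate, because $z^3-z=1$ has a single real root, which is simple. Hence $\partial_pH(q,\cdot)$ has degree $\pm1$ on $B$.

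Finally, replace $H$ by $tH$ for small $t>0$. Since $(Q-q)/t\to\partial_pH$ uniformly, $\mathrm{lk}(tH)=\pm1$. The vector field of $H$ has no zero on the compact manifold $W$, so its time-$t$ map has no fixed point for small $t$. ∎
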